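\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FM}{\mathfrak{M}}
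\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[An intersection theorem for $K3$ categories]{$K3$ categories, an intersection theorem for rational equivalence, and the Beauville--Voisin filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CA$ be the $K3$ category of a $K3$ surface, a cubic $4$-fold, or a Gushel--Mukai $4$-fold or $6$-fold, with no genericity assumption. We prove that two subvarieties of complementary dimension in a moduli space of stable objects in $\CA$ always contain rationally equivalent points. More generally, every half-dimensional subvariety of a product of moduli spaces contains a point whose total class is canonical.

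The sheaf/cycle correspondence conjectured by Shen and Yin for cubic $4$-folds is one instance of this principle. We obtain the correspondence for all objects in all of these categories. We also compute the dimension of every rational equivalence orbit in the moduli spaces, and construct the algebraically coisotropic subvarieties predicted by Voisin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The sheaf/cycle correspondence}
For an object $\CE$ of a $K3$ category $\CA$, put $d(\CE)=\frac12\dim\Ext^1(\CE,\CE)$. Shen and Yin \cite[Speculation 0.1]{SY} proposed that $K_0(\CA)$ carries a filtration with two properties. It should contain the class of $\CE$ in its $d(\CE)$-th piece, and it should induce the Beauville--Voisin filtration \cite{V2} on the $0$-cycles of every moduli space of stable objects.

For $K3$ surfaces the filtration is O'Grady's \cite{OG}. The first property was proven in \cite{SYZ}, after work of Huybrechts, O'Grady, and Voisin \cite{Huy,OG,V1}. The comparison with Voisin's filtration is due to Voisin \cite{V1} and Li--Zhang \cite{LZ}. Twisted $K3$ surfaces are treated in \cite{CLZZ}.

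For a cubic $4$-fold $X$, Shen and Yin defined a filtration $S_\bullet(X)$ on $\CH_1(X)$ using a uniruled divisor on the Fano variety of lines. They conjectured that
\begin{equation}\label{SYconj}
c_3(\CE)\in S_{d(\CE)}(X)
\end{equation}
for every object of the Kuznetsov component \cite[Conjecture 0.3]{SY}. Their main theorem \cite[Theorem 0.4]{SY} proves this for projections of sheaves on nonsingular rational curves of degree at most $4$. Zhang \cite{Zh} formulated an analog for very general Gushel--Mukai $4$-folds and proved it for sheaves on lines and conics.

We show that \eqref{SYconj} is a special case of a statement about arbitrary subvarieties of moduli spaces.

\subsection{The intersection theorem}
Throughout, $\CA$ is one of the following:
\begin{enumerate}
\item[(i)] the derived category of a projective $K3$ surface $X$;
\item[(ii)] the Kuznetsov component of a nonsingular cubic $4$-fold $X$ \cite{Kuz};
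\item[(iii)] the Kuznetsov component of a nonsingular Gushel--Mukai variety $X$ of dimension $4$ or $6$ \cite{KP}.
\end{enumerate}
In case (iii), the duality theorem \cite[Theorem 1.6]{KP2} allows us to assume, without changing $\CA$, that $X$ is a \emph{special} Gushel--Mukai $4$-fold, that is, a double cover of a codimension $2$ linear section of $\mathrm{Gr}(2,5)$. We do so from now on.

Let $G$ be the homologically trivial part of $K_0(\CA)_\BQ$. The Chern character identifies it with the degree $0$ part of $\CH_0(X)_\BQ$ in case (i), and of $\CH_1(X)_\BQ$ otherwise. Define $c:K_0(\CA)\to G$ by
\[
c(\CE)=\ch_2(\CE)-a[o_X]\quad\text{or}\quad c(\CE)=\ch_3(\CE)-a[H]^3,
\]
respectively. Here $o_X$ is the Beauville--Voisin class \cite{BV}, $H$ is the hyperplane class, and $a\in\BQ$ makes the degree zero. The map $c$ depends only on $\CA$; see Remark \ref{intrinsic}. By a \emph{moduli space} we mean a nonsingular projective moduli space of stable objects in $\CA$.

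\begin{thm}\label{main}
Let $M_1,\dots,M_r$ be moduli spaces of dimensions $2d_1,\dots,2d_r$. Every closed subvariety
\[
Z\subset M_1\times\dots\times M_r,\qquad \dim Z\geq d_1+\dots+d_r,
\]
contains a point $(\CE_1,\dots,\CE_r)$ with $c(\CE_1)+\dots+c(\CE_r)=0$. The bound on $\dim Z$ is optimal.
\end{thm}

Two points of a moduli space are rationally equivalent exactly when $c$ takes the same value on them \cite{MZ}. Since the shift changes the sign of $c$, we obtain the following analog of B\'ezout's theorem.

\begin{cor}\label{bezout}
If closed subvarieties $Z_1,Z_2$ of a moduli space $M$ satisfy $\dim Z_1+\dim Z_2\geq\dim M$, then some point of $Z_1$ is rationally equivalent in $M$ to some point of $Z_2$.
\end{cor}

The subvarieties may be disjoint, and they need not be isotropic or coisotropic. To our knowledge, Theorem \ref{main} is new even for $K3$ surfaces.

\subsection{The filtration and the orbits}
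Let $D$ be an irreducible uniruled divisor in a $4$-dimensional moduli space. We set $S_0=\{0\}$ and
\[
S_i=\{c(\CE_1)+\dots+c(\CE_i):\CE_1,\dots,\CE_i\in D\}\subset G.
\]
If $\CE$ is a point of a moduli space of dimension $2d$, then Theorem \ref{main} for $Z=\{\CE[1]\}\times D^d$ gives $c(\CE)\in S_d$. A version of the theorem for stacks gives the complete statement.

\begin{thm}\label{filtration}
The sets $S_i$ depend neither on $D$ nor on the moduli space containing it.
\begin{enumerate}
\item[(a)] Every object $\CE\in\CA$ satisfies $c(\CE)\in S_{d(\CE)}$. In particular, \eqref{SYconj} holds for every nonsingular cubic $4$-fold.
\item[(b)] Let $M$ be a moduli space of dimension $2d$, and let $0\leq i\leq d$. For $\alpha\in G$ the following are equivalent:
\begin{enumerate}
\item[(1)] $\alpha\in S_i$;
\item[(2)] $\alpha\in c(Z)$ for every closed subvariety $Z\subset M$ of dimension $d+i$;
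\item[(3)] $c^{-1}(\alpha)\subset M$ contains a subvariety of dimension $d-i$.
\end{enumerate}
\item[(c)] For $0\leq i\leq d$, the variety $M$ contains an algebraically coisotropic subvariety of codimension $i$ whose general fibers are $i$-dimensional constant cycle subvarieties.
\end{enumerate}
\end{thm}

Voisin's group $S_i\CH_0(M)$ is spanned by the points whose rational equivalence orbit has dimension at least $d-i$. Thus (a) and (b) say that $c^{-1}(S_\bullet)$ has both properties proposed in \cite[Speculation 0.1]{SY}, with Voisin's definition of the Beauville--Voisin filtration. Part (c) is \cite[Conjecture 0.4]{V2} for $M$. In case (iii), part (a) is a correspondence of the kind proposed in \cite{Zh}, stated with $c$ in place of the modified Chern class used there. It covers the Hodge-special varieties and all Mukai vectors.

\subsection{Method}
In Section \ref{secfam} we attach an integer, the excess, to a family of objects. It does not decrease under extensions or Harder--Narasimhan decompositions. In Section \ref{seccrit} this lets us move two given families into one moduli space. A Brill--Noether argument then compares their classes after adding the classes of a much larger moduli space. We remove this summand by means of the Lefschetz trace formula and an ample constant cycle curve. The last device, and the idea of measuring the filtration by dimensions of orbits, come from Voisin \cite{V1}.

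The argument requires constant cycle Lagrangians for a generating set of Mukai vectors. In Section \ref{secdual} we obtain them from a duality of $\CA$. Some are fixed loci of antisymplectic involutions, as in \cite{Zh,FMOS,PPZ2}. The others come from a correspondence modeled on Voisin's self-map of the Fano variety of lines \cite{V0}. We do not know how to construct such Lagrangians in an arbitrary $K3$ category, and we do not prove the speculation in that generality.

\subsection{Conventions}
We work over $\BC$, and all functors are derived. For subsets $U,U'\subset G$, we write $U+U'$ for the set of sums and $U^{(n)}$ for the sum of $n$ copies of $U$.

\section{Families of objects}\label{secfam}

In this section we develop the operations on families used in the proof of Theorem \ref{main}. They rely only on the general properties of $\CA$ recalled first.

\subsection{Moduli spaces and cycle classes}
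Let $\Lambda$ be the Mukai lattice of $\CA$, with pairing $(-,-)=-\chi(-,-)$. Its algebraic part $N$ has signature $(2,\rho)$. For $v\in N$ put $d(v)=\frac12v^2+1$. Objects with Mukai vector $v$ and without negative self-extensions form an Artin stack $\FM(v)$, locally of finite type \cite{Lie}.

We use the following facts about stability conditions in the distinguished component; see \cite{BM}, \cite[Sections 21 and 29]{BLMNPS}, and \cite[Theorems 1.4 and 1.5]{PPZ}.
\begin{enumerate}
\item[(M1)] Semistable objects of class $v$ and fixed phase form an open substack of finite type. The stable locus is a $\mathbb{G}_m$-gerbe over a nonsingular space of dimension $2d(v)$.
\item[(M2)] Suppose that $v$ is primitive, $v^2\geq-2$, and there are no strictly semistable objects of class $v$. Then the moduli space is nonempty, projective, and of $K3^{[d(v)]}$ type. For $v^2\geq0$, the Mukai map $\theta$ identifies its second cohomology with $v^\perp\subset\Lambda$, or with $v^\perp/\BZ v$ if $v^2=0$. The Bayer--Macr\`i class is ample.
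\end{enumerate}

We call a stability condition $\sigma$ \emph{rational} if its central charge is the orthogonal projection $\pi$ onto a positive definite plane $\Pi\subset N_\BQ$, with $\Pi_\BR$ identified isometrically with $\BC$. Then $\pi(N)$ is a lattice of rank $2$, and $\Pi^\perp\subset N_\BQ$ is negative definite. The Bayer--Macr\`i class is a nonzero multiple of $\theta(h)$, where $h$ spans $\Pi\cap v^\perp$.

Fix a rational $\sigma$, with slicing $\CP$. For primitive $v$, let $M(v)$ be the moduli space for a generic stability condition sufficiently close to $\sigma$, chosen so that $M(-v)=M(v)[1]$. Its objects are $\sigma$-semistable, and it contains the $\sigma$-stable ones. If $\pi(v)$ is primitive in $\pi(N)$, no perturbation is needed.

A map from a nonsingular variety $Y$ to $G$ is \emph{algebraic} if it is induced by a $\BQ$-cycle on $Y\times X$. We denote all such maps by $c$. A subset $U\subset G$ is \emph{closed} if it is a finite union of images of nonsingular projective varieties under algebraic maps. The preimage of a closed set under an algebraic map is a countable union of Zariski closed subsets. In particular, if a very general point of an irreducible variety maps into $U$, then every point does.

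The argument of Marian and Zhao \cite{MZ} shows that the fibers of $c$ on a moduli space $M$ are the rational equivalence orbits; see \cite[Proposition 3.5]{SY}. It applies in all our cases, because $\ch(\CE)$ is determined by the Mukai vector and $c(\CE)$. Mumford's theorem \cite{Mum} then gives the following.
\begin{enumerate}
\item[(M3)] A subvariety of $M$ on which $c$ is constant has dimension at most $\frac12\dim M$, and the orbit of a very general point is countable. Hence, if $\dim Y<\dim M$, the class of a very general point of $M$ does not lie in $c(Y)$.
\end{enumerate}

\subsection{Excess}
A \emph{family} $\CV$ is a nonempty constructible subset of a finite type open substack of $\FM(v_1)\times\dots\times\FM(v_r)$. We call the factors its \emph{entries}. Its \emph{charge}, \emph{excess}, and set of \emph{values} are
\[
v(\CV)=\sum v_i,\qquad e(\CV)=\dim\CV-\tfrac12\sum v_i^2,\qquad
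c(\CV)=\Big\{\sum c(\CE_i):(\CE_i)\in\CV\Big\}.
\]
Here $\dim\CV$ is the dimension in the sense of stacks. All three are additive in products and unchanged by even shifts of entries. There are two basic examples.
\begin{itemize}
\item A subvariety $Z\subset M_1\times\dots\times M_r$ gives a family of excess $\dim Z-\sum d_i$.
\item A single object $\CE\in\FM(v)$ has excess $-\dim\Hom(\CE,\CE)-\frac12v^2=-d(\CE)$.
\end{itemize}
We say that $\CV$ \emph{reduces to} $\CV'$ if $v(\CV')=v(\CV)$, $e(\CV')\geq e(\CV)$, and $c(\CV')\subset c(\CV)$. The reductions below change only the entries mentioned.

A filtration of an object $\CE$ with factors $\CE_1,\dots,\CE_s$, starting from the subobject $\CE_1$, gives complexes
\begin{equation}\label{complexes}
K^{++}\subset K^+\subset K=\RHom(\CE,\CE).
\end{equation}
Here $K^+$ preserves the filtration and $K^0=K^+/K^{++}=\bigoplus\RHom(\CE_i,\CE_i)$. The quotient $K^-=K/K^+$ is built from the $\RHom(\CE_i,\CE_j)$ with $i<j$. Serre duality gives $K^{++}\simeq(K^-)^\vee[-2]$.

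For the Harder--Narasimhan filtration, $K^-$ lies in degrees $\geq1$ and $K^{++}$ in degrees $\leq1$. Thus $H^1(K^+)$ injects into $H^1(K)$ and surjects onto $H^1(K^0)$. This gives Mukai's inequality
\begin{equation}\label{mukai}
\sum d(\CE_i)\leq d(\CE).
\end{equation}

\begin{lem}\label{HN}
A family reduces to one in which a given entry is replaced by its Harder--Narasimhan factors, of fixed classes and phases.
\end{lem}

\begin{proof}
The stacks of filtered objects are algebraic \cite{TV}, and there are countably many Harder--Narasimhan types. We may therefore pass to a subfamily of the same dimension on which the factors have fixed phases and classes $g_1,\dots,g_s$.

Since $K$ and $K^0$ have no negative cohomology, neither do $K^+$ and $K^{++}$. A fiber of the map to the factors has tangent space $H^1(K^{++})$ and automorphism group of dimension $h^0(K^{++})$. Its dimension is therefore at most
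\[
-\chi(K^{++})=\sum_{i<j}(g_i,g_j)=\tfrac12\Big(\sum g_i\Big)^2-\tfrac12\sum g_i^2.\qedhere
\]
\end{proof}

\begin{lem}\label{extension}
Suppose that two entries $\CE_1,\CE_2$ lie in a common heart. The family reduces to one in which they are replaced by extensions $0\to\CE_1\to\CE\to\CE_2\to0$. If $(v_1,v_2)>0$, we may use only nonsplit extensions.
\end{lem}

\begin{proof}
We may assume that the dimensions of all Ext groups between $\CE_1$ and $\CE_2$ are constant. Put $m=\dim\Hom(\CE_1,\CE_2)$. The stack of extensions has relative dimension
\[
\dim\Ext^1(\CE_2,\CE_1)-\dim\Hom(\CE_2,\CE_1)=(v_1,v_2)+m
\]
over the family. The fibers of the map remembering only $\CE$ and the other entries lie in Quot spaces with tangent spaces $\Hom(\CE_1,\CE_2)$. They have dimension at most $m$, so the dimension of the family grows by at least $(v_1,v_2)$. If $(v_1,v_2)>0$, then $\Ext^1(\CE_2,\CE_1)\neq0$ and the nonsplit extensions are dense.
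\end{proof}

\begin{lem}\label{stabilize}
Fix $u\in N$ and a closed interval $I$ of length $<\frac12$. Suppose that some entries of a family lie in $\CP(I)$ and have total class $x\in u+\Pi$. If $|\pi(x)|$ exceeds a constant depending only on $u$ and $I$, the family reduces to one in which these entries are replaced by a single semistable entry.
\end{lem}

\begin{proof}
By Lemma \ref{extension} we can merge the entries into one. Among all reductions in which this entry lies in $\CP(I)$ and has constant Harder--Narasimhan type, choose one whose Harder--Narasimhan polygon has least area. This is possible because $\pi(N)$ is discrete.

Suppose that the entry is unstable. Split it by Lemma \ref{HN}. Let $\CE'$ be the factor of largest phase, and merge the other factors into an entry $\CE''$. Write $x',x''$ for their classes, and use the subscript $\perp$ for components in $\Pi^\perp$. Negative definiteness gives
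\[
(x'_\perp,x''_\perp)=\tfrac14\big(u_\perp^2-(x'_\perp-x''_\perp)^2\big)\geq\tfrac14u_\perp^2.
\]
The nonzero lattice vectors $\pi(x')$ and $\pi(x'')$ lie in a fixed acute sector and have sum $\pi(x)$. Their product is thus at least $\epsilon|\pi(x)|$ for a fixed $\epsilon>0$. Hence $(x',x'')>0$ when $|\pi(x)|$ is large.

We can now pass to nonsplit extensions $0\to\CE''\to\CE\to\CE'\to0$. The polygon of $\CE$ is contained in the original one. If they were equal, the first factor of $\CE$ would map isomorphically to $\CE'$ and split the extension. So the area has decreased, a contradiction.
\end{proof}

\subsection{A Brill--Noether argument}
The next proposition applies to all subvarieties of $M(x)$ at once.

\begin{prop}\label{BN}
Let $x\in N$ satisfy $x^2>0$, with $\pi(x)$ primitive in $\pi(N)$. Let $0\neq h\in\Pi\cap N$ be orthogonal to $x$. Let $w_0\in N$ be such that $k=(w_0,x)+1$ lies in $[1,2d(x)]$. Suppose that $n$ is sufficiently large and that $w=w_0+nh$ and $w-x$ are primitive. Then every closed subvariety $W\subset M(x)$ of dimension at least $k$ satisfies
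\[
c(M(w))\subset c(W)+c(M(w-x)).
\]
\end{prop}

\begin{proof}
We may assume that $\dim W=k$. Let $\phi$ be the phase of the objects of $M(x)$. For large $n$, we can take the phase of $\CF\in M(w)$ close to $\phi+\frac12$ or to $\phi-\frac12$. We treat the first case. The second is the same, using fibers of maps $\CF\to\CE$ in place of cones of maps $\CE\to\CF$.

\medskip\noindent\emph{Step 1. For every $\CF\in M(w)$ there is $\CE\in W$ with $\Hom(\CE,\CF)\neq0$.}

Choose a Severi--Brauer variety $p:P\to M(x)$ carrying a universal object $\CE$. Let $\zeta$ be a rational cohomology class on $P$ restricting to the point class on the fibers. The Chern character of $\RHom(\CE,\CF)$ is linear in $w$. Hence
\[
\gamma_n=p_*\big(c_k(-\RHom(\CE,\CF))\cdot\zeta\big)\in H^{2k}(M(x),\BQ)
\]
is a polynomial in $n$ with leading term $\pm n^k\theta(h)^k/k!$. One of $\pm\theta(h)$ is ample. The integral over $W$ of any fixed class is bounded by a constant times the degree of $W$. Thus $\int_W\gamma_n\neq0$ for all $n$ beyond a bound independent of $W$.

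We have $\Ext^2(\CE,\CF)=\Hom(\CF,\CE)^\vee=0$ by stability. If $\Hom(\CE,\CF)$ also vanished on $W$, the spaces $\Ext^1(\CE,\CF)$ would form a vector bundle of rank $(x,w)=k-1$ on $p^{-1}(W)$. This would force $\int_W\gamma_n=0$.

\medskip\noindent\emph{Step 2. For very general $\CF$, every nonzero map $\CE\to\CF$ with $\CE\in M(x)$ has a stable cone.}

The cone $\CG$ is a nonsplit extension of $\CE[1]$ by $\CF$. Refine its Harder--Narasimhan filtration to one with stable factors $\CG_1,\dots,\CG_s$ of classes $g_i$, and suppose that $s\geq2$. No factor has phase $\phi+1$, since a stable subobject of that phase would map isomorphically to $\CE[1]$.

Write $(a_i,b_i)$ for the coordinates of $\pi(g_i)$ in the orthonormal basis of $\Pi_\BR$ pointing along $h$ and $\pi(x)$. Each $\pi(g_i)$ is a nonnegative combination of $\pi(w)$ and $-\pi(x)$, and their sum is $\pi(w)-\pi(x)$. So $\sum|b_i|$ is bounded independently of $n$. The $a_i$ are positive multiples of $\epsilon=1/|h|$. Put $a=\sum a_i=n|h|+O(1)$. Then $w^2=a^2+O(1)$, and
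\[
a^2-\sum a_i^2=\sum a_i(a-a_i)\geq s\epsilon(a-\epsilon).
\]
Since $g_i^2\leq a_i^2+b_i^2$, we obtain for large $n$
\[
\sum 2d(g_i)\leq w^2-s\big(\epsilon(a-\epsilon)-2\big)+O(1)<2d(w)-2d(x).
\]
Now $c(\CF)=c(\CE)+\sum c(\CG_i)$. By (M1), the right side is parametrized by countably many varieties of dimension less than $2d(w)$. By (M3), this cannot happen for very general $\CF$.

\medskip
The two steps give $c(\CF)\in c(W)+c(M(w-x))$ for very general $\CF$. The set on the right is closed, so the same holds for all $\CF$.
\end{proof}

\section{The intersection theorem}\label{seccrit}

We now prove a form of Theorem \ref{main} for families, under three conditions which are verified in Section \ref{secdual}.

\subsection{A criterion}
A family is \emph{null} if its excess is nonnegative and its only value is $0$. Products and shifts of null families are null, so their charges form a subgroup $N_0\subset N$. Consider the following conditions.
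\begin{enumerate}
\item[(A)] There are a class $\lambda\in N$ and a nonsingular projective surface $B$ with an algebraic map $c:B\to G$, such that:
\begin{enumerate}
\item[(A1)] $B$ carries a big and nef $\BQ$-divisor $\gamma$, supported in $c^{-1}(0)$, which has positive degree on every curve on which $c$ is nonconstant;
\item[(A2)] among the semistable objects of class $\lambda$ there are a null family, a family of excess $\geq1$ with values in $c(B)$, and, for each $\beta\in c(B)$, a family of excess $\geq-1$ with constant value $\beta$.
\end{enumerate}
\item[(B)] There are nonzero classes $y_1,\dots,y_s\in\Pi\cap N$, whose rays divide $\Pi_\BR$ into acute sectors, such that each $y_i$ is the charge of a null family with a single semistable entry.
\item[(C)] The group $N/N_0$ is finite cyclic.
\end{enumerate}
We write $S_i=c(B)^{(i)}$. In Section \ref{secBV} we check that this agrees with the definition in the introduction.

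\begin{thm}\label{criterion}
Assume \textup{(A)}, \textup{(B)}, and \textup{(C)}. Let $\CW$ be a family with constant value $\alpha$, and let $\CZ$ be a family with values in a closed set $U$. If
\[
e(\CW)+e(\CZ)\geq0\quad\text{and}\quad v(\CW)-v(\CZ)\in N_0,
\]
then $\alpha\in U$.
\end{thm}

We assume (A), (B), and (C) for the rest of this section.

\subsection{Comparison of families}
We first obtain the conclusion after adding a common summand.

\begin{prop}\label{compare}
Let $\CZ$ be a family of excess $\geq j$ with values in a closed set $U_2$. Suppose that each $\alpha$ in a set $U_1\subset G$ is the constant value of a family $\CW_\alpha$ of excess $\geq-j$. Assume that the entries of $\CW_\alpha$ are semistable, with classes independent of $\alpha$, and that $v(\CW_\alpha)-v(\CZ)\in N_0$. Then there are $t\geq0$ and a primitive $w$ with $w^2>0$ such that
\[
U_1+S_t+c(M(w))\subset U_2+S_t+c(M(w)).
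\]
\end{prop}

\begin{proof}
Let $\delta$ be the absolute value of the discriminant of $N$, and let $0\leq t<2\delta$. Using (A2), add $2\delta$ entries of class $\lambda$ to each family, $2\delta-t$ of them null. We obtain a family of excess $\geq j+t$ with values in $U_2+S_t$. For each element of $U_1+S_t$ we also obtain a family of excess $\geq-j-t$ with that constant value. The choices in Steps 1 and 2 depend only on the classes of the entries, so they can be made before $t$ is chosen.

\medskip\noindent\emph{Step 1. Aligning the phases and the charges.}

Number the $y_i$ in cyclic order. Call a family \emph{narrow} if its entries are semistable with phases within $\frac18$ of a fixed phase of $y_1$.

By Lemma \ref{HN}, we may take all entries of any family to be semistable. The central charge of an entry makes an acute angle with some $y_i$. Multiply the family by many copies of the null family of charge $y_i$, and apply Lemma \ref{stabilize}. The entry becomes a semistable one whose direction is as close to $y_i$ as we wish. Repeat with $y_{i-1},\dots,y_1$. In this way every family reduces to a narrow one after multiplication by null families of charges $y_i$.

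Apply this procedure to the null family of charge $y_i$, using only $y_{i-1},\dots,y_1$. By induction, $y_i$ lies in the group generated by the charges of narrow null families. Applying it to arbitrary null families shows that this group is $N_0$.

We can therefore make all our families narrow, and then multiply them by narrow null families so that they have the same charge $u$.

\medskip\noindent\emph{Step 2. Passing to one moduli space.}

Let $m$ be the product of the primes dividing $y_1$ in $\pi(N)$. By (C), the group $\pi(N_0)$ is not contained in $p\,\pi(N)$ for any prime $p$. Also, charges of narrow null families represent all classes of $N_0/mN_0$. After adding such a charge to $u$, we may thus assume that $\pi(u)$ is not divisible by any prime factor of $m$ and is not proportional to $y_1$.

There are then arbitrarily large $n$ for which $x=u+ny_1$ has $\pi(x)$ primitive. Fix a large such $n$. By Lemma \ref{stabilize}, our families reduce to subsets of $M(x)$. Put $k=d(x)-j-t$; we may assume $1<k<2d(x)-1$. Taking closures, we find
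\begin{itemize}
\item a closed subvariety $Z\subset M(x)$ with $\dim Z\geq2d(x)-k$ and $c(Z)\subset U_2+S_t$;
\item for each $\alpha\in U_1+S_t$, a closed subvariety $W_\alpha\subset M(x)$ with $\dim W_\alpha\geq k$ and $c(W_\alpha)=\{\alpha\}$.
\end{itemize}

\medskip\noindent\emph{Step 3. Applying Proposition \ref{BN}.}

Choose a class in $N/2N$ different from $0$ and $x$. As $w_0$ runs through it, the integers $(w_0,x)$ fill a residue class modulo a divisor of $2\delta$. So we can choose $t$ and $w_0$ with $(w_0,x)=k-1$.

Let $h$ generate $\Pi\cap N\cap x^\perp$. Neither $w_0$ nor $w_0-x$ is proportional to $h$, as neither is orthogonal to $x$. Hence only finitely many primes divide $w=w_0+n'h$ or $w-x$ for some $n'$. Each odd prime excludes at most two residues of $n'$, and the prime $2$ does not exclude even $n'$. Thus $w$ and $w-x$ are both primitive for arbitrarily large $n'$.

Apply Proposition \ref{BN} to $(h,w_0)$ and to $(-h,x-w_0)$. Since $(x-w_0,x)+1=2d(x)-k$, we get
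\[
c(M(w))\subset\alpha+c(M(w-x)),\qquad c(M(x-w))\subset c(Z)+c(M(-w)).
\]
Negating the first inclusion and combining it with the second gives
\[
\alpha+c(M(-w))\subset c(Z)+c(M(-w)).
\]
This proves the proposition, with $-w$ in place of $w$.
\end{proof}

\subsection{Cancellation}
The summand $c(M(w))$ can be cancelled after taking multiples, and the summand $S_t$ can be cancelled outright.

\begin{lem}\label{trace}
Let $U_1=c(Y)$ with $Y$ irreducible and projective, let $U_2$ be closed, and let $M=M(w)$. If $U_1+c(M)\subset U_2+c(M)$, then $U_1^{(n)}\subset U_2^{(n)}$ for some $n\geq1$.
\end{lem}

\begin{proof}
Consider the locus
\[
\{(y,\CF,\CF')\in Y\times M\times M:c(y)+c(\CF)-c(\CF')\in U_2\}.
\]
It is a countable union of closed subvarieties, and it surjects onto the product of the first two factors. So it contains an irreducible closed subvariety $R$ which is surjective and generically finite over that product.

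For general $y$, the fiber $R_y$ is a self-correspondence of $M$ of dimension $\dim M$. Its action $\varrho$ on $H^*(M,\BQ)$ is independent of $y$. It is not nilpotent, because $R_y$ has positive degree over the first factor. Hence $\tr(\varrho^n)\neq0$ for some $n\geq1$. As $M$ has no odd cohomology, this trace is the Lefschetz number.

It follows that for general $y_1,\dots,y_n$ there are $\CF_1,\dots,\CF_n$ with $(\CF_i,\CF_{i+1})\in R_{y_i}$, the indices being taken modulo $n$. Summing the relations gives $\sum c(y_i)\in U_2^{(n)}$. By closedness this holds on all of $Y^n$.
\end{proof}

\begin{lem}\label{cancel}
If $U$ is closed and $\alpha+S_r\subset U+S_r$, then $\alpha\in U$.
\end{lem}

\begin{proof}
Suppose first that $r=1$. As in the previous proof, there are a nonsingular projective surface $R$ and maps $f,g:R\to B$, with $f$ surjective, such that
\[
\alpha+c(f(p))-c(g(p))\in U\quad\text{for all }p\in R.
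\]
It suffices to find $p$ with $c(f(p))=c(g(p))$. If $c\circ g$ is constant, such a point exists because $f$ is surjective. Otherwise $g^*\gamma$ is nef and numerically nontrivial by (A1), while $f^*\gamma$ is big and nef. The Hodge index theorem gives $f^*\gamma\cdot g^*\gamma>0$. So there is a point $p$ with both $f(p)$ and $g(p)$ in the support of $\gamma$, where $c$ vanishes.

For general $r$, apply this case to $\alpha+\beta$ and $U+S_{r-1}$ for each $\beta\in S_{r-1}$, and use induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Lemma \ref{HN} and Proposition \ref{compare} give
\begin{equation}\label{padded}
\alpha+S_t+c(M)\subset U+S_t+c(M)
\end{equation}
for some $M=M(w)$. We claim that $c(M)+U'=S_r$ for some $U'\subset G$ and some $r$. Granting this, add $U'$ to both sides of \eqref{padded} and apply Lemma \ref{cancel}.

Let $\nu=|N/N_0|$, $m=\nu d(w)$, and $V=c(M)^{(\nu)}$. The family $M^\nu$ has excess $m$, and each of its points has excess $-m$. By (A2), there is a family of excess $\geq m$ with values in $S_m$, and each element of $S_m$ is the constant value of a family of excess $\geq-m$. The charges $\nu w$ and $m\lambda$ of these families lie in $N_0$.

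So Proposition \ref{compare} applies both to $(V,S_m)$ and to $(S_m,V)$. By Lemma \ref{trace},
\[
(V+S_a)^{(n)}\subset S_{n(m+a)},\qquad S_{n'(m+a')}\subset(V+S_{a'})^{(n')}
\]
for some $a,a'\geq0$ and $n,n'\geq1$. These inclusions persist when $a,a'$ are increased and $n,n'$ are replaced by multiples. We may thus take $a=a'$ and $n=n'$. Then $(V+S_a)^{(n)}=S_{n(m+a)}$, which proves the claim.
\end{proof}

\section{Dualities and null families}\label{secdual}

This section is devoted to the following result.

\begin{thm}\label{verify}
Each of the categories \textup{(i)--(iii)} has a rational stability condition satisfying \textup{(A)} and \textup{(B)}, and $N_0=N$.
\end{thm}

For a $K3$ surface, choose a rational $\sigma$ for which the skyscraper sheaves are stable. Let $\lambda$ be their class, let $B=X$, and let $\gamma$ be an ample divisor with rational components. This gives (A). The construction of \cite[Theorem 0.5]{SYZ}, applied to products of constant cycle curves, gives a half-dimensional subvariety with $c=0$ in every $M(v)$. This gives (B) and $N_0=N$. From now on $X$ is a $4$-fold.

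\subsection{Uniruled divisors}
We begin by reducing (A) to the existence of a single surface.

\begin{prop}\label{surface}
Let $\lambda^2=2$. If $F=M(\lambda)$ contains a surface on which $c=0$, then \textup{(A)} holds.
\end{prop}

\begin{proof}
We use rational coefficients. Write $H^2(F)=\NS\oplus T$, and recall that $H^4(F)=\Sym^2H^2(F)$. A class $\xi\in H^4(F)$ is determined by the quadratic form $y\mapsto\int\xi y^2$. We regard this form as a self-adjoint endomorphism $A_\xi$ of $H^2(F)$, or as a symmetric tensor, using the Beauville--Bogomolov form. The Fujiki relation gives
\begin{equation}\label{fujiki}
2\int\xi\xi'=\tr(A_\xi A_{\xi'})-\tfrac1{25}\tr(A_\xi)\tr(A_{\xi'}).
\end{equation}
Let $L=(T\cdot H^2(F))^\perp$. The map $\xi\mapsto A_\xi$ identifies $L$ with $\Sym^2\NS$, and \eqref{fujiki} is nondegenerate on it. Surfaces on which $c=0$ are Lagrangian, so their classes span a nonzero subspace $L_0\subset L$. We claim that $L_0=L$.

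Let $R$ be an ample class. Deform $(F,R)$ to a very general polarized variety $F'$, which has Picard number one. By \cite{CMP}, it contains a uniruled divisor. Let $j:P\to F'$ be a nonsingular model of this divisor, with ruling $q:P\to B'$ over a nonsingular surface. Consider the self-adjoint operator $\Psi=j_*q^*q_*j^*$ on $H^4(F')$.

Since $j^*(R^\perp)\subset q^*H^2(B')$, the operator $\Psi$ kills $\Sym^2R^\perp$ and acts on $R\cdot R^\perp$ by a nonzero scalar. The orthogonal complement of these two spaces is a line. Its eigenvalue is also nonzero, because
\[
\int\Psi(R^2)R^2=(q_*j^*R^2)^2>0.
\]
Indeed, a multiple of $q_*j^*R^2$ is represented by irreducible curves through two general points. So the orthogonal projection onto $(\Sym^2R^\perp)^\perp$ is a polynomial in $\Psi$.

The correspondence defining $\Psi$ is supported on pairs of rationally equivalent points, and so is its specialization to $F$. This specialization therefore preserves $L_0$. We conclude that $L_0\subset\Sym^2\NS$ is stable under the orthogonal projection $p_R$ onto the space of tensors $R\cdot\NS$. As ample classes are Zariski dense, $L_0\otimes\BC$ is stable under $p_R$ for every nonisotropic $R\in\NS_\BC$.

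Choose a real form of $\NS_\BC$ on which the Beauville--Bogomolov form is positive definite. Then \eqref{fujiki} is positive definite on its symmetric square, since $\dim\NS<25$. For independent real $R,R'$, the powers of $p_Rp_{R'}$ converge to the orthogonal projection onto the line spanned by the tensor $RR'$. A fixed nonzero element of $L_0$ is not orthogonal to a general such tensor, and these tensors span. This proves the claim.

Now let $D\subset F$ be an irreducible uniruled divisor \cite{CMP}. Let $B$ be a resolution of the surface in the Chow variety of $F$ which parametrizes its ruling. Write $q:P\to B$ and $j:P\to F$ for the family of cycles. Each cycle is a connected union of rational curves, so $c$ descends to $B$, and $c(B)=c(D)$. The given surface, the divisor $D$, and these rational curves provide (A2).

For an ample class $R$, the class $\eta=q_*j^*R^2$ is the pull-back of an ample class on the Chow variety. It is big and nef, and it has degree zero only on curves along which the cycle is constant. Write $R^2=\ell+\ell'$ with $\ell\in L$ and $\ell'\in T\cdot H^2(F)$. The class $\ell'$ has degree zero on uniruled surfaces, so $\eta$ is numerically equivalent to $q_*j^*\ell$. Since $\ell\in L_0$, the latter is represented by a $\BQ$-divisor supported in $c^{-1}(0)$. This is (A1).
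\end{proof}

\subsection{The duality}
For a cubic $4$-fold, $\CA$ is the right orthogonal of $\CO_X,\CO_X(1),\CO_X(2)$. For a Gushel--Mukai $4$-fold, it is the right orthogonal of $\CO_X,\mathcal U^\vee,\CO_X(1),\mathcal U^\vee(1)$, where $\mathcal U$ is the tautological bundle of rank $2$. In the two cases we put
\[
\BD\CE=\CE^\vee(-1)[1]\qquad\text{and}\qquad\BD\CE=\mathbb L_{\CO_X}(\CE^\vee)[1],
\]
where $\mathbb L$ denotes left mutation. Serre duality on $X$ shows that $\BD$ preserves $\CA$. It is an anti-equivalence, defined in families, with $\BD^2\simeq\mathrm{id}$. We have $c\circ\BD=c$; for cubics this uses $H\cdot\CH^2(X)\subset\BQ H^3$ \cite[Lemma 2.2]{SY}. Moreover
\begin{equation}\label{swap}
\RHom(\BD\CE',\CE)=R\Gamma(X,\CE'\otimes\CE(a))[-1],
\end{equation}
with $a=1$ and $a=0$, respectively. Up to a scalar, applying $\BD$ to morphisms corresponds to exchanging the two factors in \eqref{swap}.

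\begin{prop}\label{duality}
There are a rational stability condition $\sigma$ satisfying \textup{(B)} and a class $\lambda\in\Pi\cap N$ with $\lambda^2=2$, such that:
\begin{enumerate}
\item[(a)] $\BD$ acts on $\Lambda$ by $u\mapsto(u,\lambda)\lambda-u$;
\item[(b)] arbitrarily close to $\sigma$ there is a rational $\sigma_+$, generic for $\lambda$, whose plane contains $\lambda$, for which $\lambda$ has phase $\frac12$, and whose slicing satisfies $\BD\CP_+(\phi)=\CP_+(1-\phi)$;
\item[(c)] $F=M_{\sigma_+}(\lambda)$ contains a surface on which $c=0$.
\end{enumerate}
\end{prop}

In the proof, $\BD\sigma$ denotes the stability condition with slicing $\phi\mapsto\BD\CP(1-\phi)$ and central charge $-\overline{\pi\circ\BD}$.

\begin{proof}[Proof for cubic $4$-folds]
Take the stability condition of \cite{BLMS}. Its central charge factors through the projection to the canonical lattice $A_2$, so we can normalize it to be rational with $\Pi=(A_2)_\BQ$. By \cite[Theorem 1.1]{LPZ}, there is a root $\lambda\in A_2$ such that $F=M_\sigma(\lambda)$ is the Fano variety of lines. Its objects are the nonsplit extensions
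\[
\CO_X(-1)[1]\to P_l\to\CI_l.
\]
We give them phase $\frac12$. Since $c(P_l)=\frac13[H]^3-[l]$, Voisin's surface of canonical lines gives (c); see the proof of \cite[Lemma 1.4]{SY}.

Dualizing the triangle shows that $\BD P_l$ has cohomology sheaves $\CO_X(-1)$ and $\CI_l$ in degrees $-1$ and $0$. As it lies in $\CA$, it is isomorphic to $P_l$. The action of $\BD$ on $A_2^\perp\simeq H^4_{\mathrm{prim}}(X,\BZ)$ is $-1$. On $A_2$ it therefore fixes $\lambda$ and is nontrivial on the discriminant group. This gives (a).

For (b) we take $\sigma_+=\sigma$ and show that $\sigma'=\BD\sigma$ equals $\sigma$. The two have the same central charge, and all $P_l$ are stable of phase $\frac12$ for both. Write $\CA_k$ and $\CA'_k$ for the hearts with phases in $(k+\frac12,k+\frac32]$. If $\CE$ lies in either, then $\Ext^i(P_l,\CE)$ vanishes unless $|i+k|\leq1$. For $i=-k-1$ it is nonzero for only finitely many $l$.

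Let $\CE\in\CA_0$, and let $\CE'\in\CA'_k$ be its nonzero $\sigma'$-cohomology object with $k$ largest. Suppose that $k\geq2$. The long exact sequence for $\CE'\to\CE$ and the vanishing above give $\RHom(P_l,\CE')=0$ for all but finitely many $l$. The class $u$ of $\CE'$ then satisfies $(u,\lambda)=0$ and $\theta(u)=0$. So $u=0$, which is impossible for a nonzero object of $\CA'_k$. Thus $\CA_{\leq0}\subset\CA'_{\leq1}$, and by symmetry $\CA'_{\leq0}\subset\CA_{\leq1}$.

Taking orthogonals gives $\CA'_{\geq1}\subset\CA_{\geq0}$. For $\CE\in\CA_0$, consider the triangle $\CE''[-1]\to\CE'\to\CE$ with $\CE'\in\CA'_1$ and $\CE''\in\CA'_{\leq0}$. These inclusions show that $\CE'\in\CA_0\cap\CA'_1$. The central charges agree, so $\CE'=0$. Hence $\CA_{\leq0}\subset\CA'_{\leq0}$, and by symmetry the hearts coincide. So $\sigma=\sigma'$.

For (B) we use the six roots $y$ of $A_2$. They are primitive in $A_2^\vee\supset\pi(N)$, so there are no strictly semistable objects of class $y$. The autoequivalence $\CE\mapsto\mathbb L_{\CO_X}(\CE(1))$ preserves $c$, and together with the shift it permutes the roots transitively. For a very general cubic, the images of the $P_l$ under its powers are stable \cite[Lemma A.5]{BLMS}. In that case each $M(y)$ contains a surface with $c=0$. The stability conditions of \cite{BLMS} vary in families, with smooth proper relative moduli spaces \cite[Sections 21, 30, and 31]{BLMNPS}. So these surfaces specialize to every nonsingular cubic.
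\end{proof}

\begin{proof}[Proof for Gushel--Mukai $4$-folds]
Let $\tau$ be the autoequivalence induced by the covering involution. It commutes with $\BD$. It acts as $1$ on the canonical lattice $A_1^{\oplus2}\subset\Lambda$ and as $-1$ on the complement. Also $c\circ\tau=-c$, because $\CH_1$ of the base of the cover has rank one.

The stability condition $\sigma$ of \cite{PPZ} is fixed by $\tau$ \cite[Theorem 8.2]{PPZ2}. So we can normalize it to be rational with $\Pi=(A_1^{\oplus2})_\BQ$. Numerical stability conditions fixed by $\tau$ correspond to Serre invariant ones on the Kuznetsov component of the branch $3$-fold, and these form a single $\widetilde{\mathrm{GL}}{}_2^+(\BR)$-orbit; see \cite[Section 1.3]{PPZ2} and \cite{PR}. Hence $\BD\sigma$ lies in the orbit of $\sigma$.

It follows that $\BD$ reverses the orientation of $\Pi$. It acts as $-1$ on the complement, which is the vanishing cohomology, and hence trivially on the discriminant group $(\BZ/2)^2$. So it fixes a root $\lambda$ of $A_1^{\oplus2}$, and (a) holds. After rotating $\sigma$, and changing the sign of $\lambda$ if necessary, we have $\BD\sigma=\sigma$ with $\lambda$ of phase $\frac12$.

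Write $\Pi=\langle\lambda,h\rangle$ with $h\perp\lambda$, and move $h$ to a nearby rational $h_+\perp\lambda$. The resulting $\sigma_+$ is fixed by $\BD$, since stability conditions are locally determined by their central charges. A strictly $\sigma_+$-semistable object of class $\lambda$ has a factor of class $u$ with
\[
(u,\lambda)=1,\qquad(u,h_+)=0,\qquad u^2\geq-2.
\]
Only finitely many such $u$ occur for $h_+$ near $h$, and none is proportional to $\lambda$. A general $h_+$ avoids them all. This proves (b).

Let $\CE$ vary over the $\sigma$-stable objects of a fixed class $u$ and phase. The pairs $(\CE,\tau\CE)$ form a null family of charge $u+\tau u=2\pi(u)$. By Lemma \ref{extension}, it reduces to one with a single semistable entry. The phases of stable objects are dense by (M2), so (B) holds.

If $\sigma$ is generic for $\lambda$, then $\tau$ acts on $F$. Its fixed locus is a nonempty surface \cite[Theorem 1.6]{PPZ2}, and $c$ vanishes on it. Otherwise there is a $\sigma$-stable object of class $u$ with $\pi(u)=\lambda/2$. Then $u+\tau u=\lambda$ and $(u,\tau u)=1-u^2>0$. We may assume that $u$ has smaller $\sigma_+$-phase than $\tau u$. The nonsplit extensions of $\tau\CE$ by $\CE$ are then $\sigma_+$-stable, and Lemma \ref{extension} gives (c).
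\end{proof}

Propositions \ref{surface} and \ref{duality} give (A) and (B). It remains to prove that $N_0=N$. In the next two subsections, stability and phases refer to $\sigma_+$.

\subsection{Classes of even rank}
Define the \emph{rank} of $u\in N$ to be $(u,\lambda)$. It is a positive multiple of the imaginary part of the central charge.

Let $\Xi$ be $\BD$ or a shift of it, and suppose that $\Xi$ preserves a moduli space. Serre duality gives
\begin{equation}\label{action}
\Xi^*\theta(u)=-\theta(\Xi u).
\end{equation}
An automorphism of a variety of $K3^{[n]}$ type is determined by its action on $H^2$; see \cite{Be} and \cite[Theorem 2.1]{HT}. By Proposition \ref{duality} (a), the duality $\BD$ therefore acts as the identity on $F$.

\begin{lem}\label{even}
Every class of even rank lies in $N_0$.
\end{lem}

\begin{proof}
Since $\lambda\in N_0$, it suffices to treat classes of rank $0$. These are generated by the classes $y$ of phase $1$ with $y^2\geq-2$. The central charge is discrete, so we may assume that $y$ is not a sum of two or more such classes. Then $y$ is primitive and admits no strictly semistable objects. By (M2), we have a nonempty moduli space $M=M_{\sigma_+}(y)$.

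The functor $\CE\mapsto(\BD\CE)[1]$ induces an involution $\iota$ of $M$ with $c\circ\iota=-c$. So $c$ vanishes on the fixed locus. If $M$ is a point, we are done. Otherwise one of $\pm\theta(\lambda)$ is an ample class of square $2$. By \eqref{action}, the involution fixes this class and acts as $-1$ on its complement. The fixed locus of such an involution is a nonempty Lagrangian subvariety. For $K3$ surfaces it is the ramification curve of a double plane, and in higher dimension this is the Main Theorem of \cite{FMOS}. Hence $y\in N_0$.
\end{proof}

Thus $N_0$ has index at most $2$, and Theorem \ref{criterion} is now available. Applied to the surface in Proposition \ref{duality} (c), it shows that
\begin{equation}\label{everysurface}
\text{every closed surface in $F$ contains a point with $c=0$.}
\end{equation}

\subsection{Classes of odd rank}
Suppose that $N$ contains a class of odd rank. We must find one such class in $N_0$.

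We work in the heart $\CP_+(0,1]$. Call the objects of $\CP_+(1)$ \emph{torsion} and those of $\CP_+(0,1)$ \emph{torsion-free}. Torsion-free objects of rank $1$ are stable. An object $\CX\in F$ has rank $2$ and satisfies $\BD\CX\simeq\CX$. We call a map $f:\CE\to\CX$ \emph{isotropic} if $\BD f\circ f=0$. The next lemma adapts the usual reduction of metabolic forms in Witt theory.

\begin{lem}\label{metabolic}
\begin{enumerate}
\item[(a)] Some $\CX\in F$ receives a nonzero isotropic map from a torsion-free object.
\item[(b)] The saturation $\CE$ of the image of any such map has rank $1$, and its inclusion $f$ fits into an exact sequence
\begin{equation}\label{selfdual}
0\to\CE\xrightarrow{\ f\ }\CX\xrightarrow{\BD f}\BD\CE\to0.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\Gamma\to F$ be a map from a nonsingular projective curve. By Tsen's theorem there is a universal object over $\Gamma$. It defines a functor $\Phi:D^b(\Gamma)\to\CA$ with $\Phi(\CO_p)\in F$. Under the isomorphism $H_2(F,\BZ)\simeq\Lambda/\BZ\lambda$ dual to $\theta$, the class of $\Gamma$ is, up to sign, the Mukai vector of $\Phi(\CO_\Gamma)$. Curves generate the integral Hodge classes in $H_2(F,\BZ)$ \cite{MO}. So we can choose $\Gamma$ such that $\Phi$ sends line bundles to objects of odd rank.

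Since $\BD$ acts trivially on $F$, it changes the universal object by a line bundle on $\Gamma$. Grothendieck duality then gives a line bundle $\CL$ with
\[
\BD\Phi(\CN)\simeq\Phi(\CN^\vee\otimes\CL)[1],
\]
functorially in $\CN\in D^b(\Gamma)$. If $\CL$ had a square root $\CN$, then $\Phi(\CN)$ would have rank $0$. So $\deg\CL$ is odd, and we can choose $\CN$ with $\CN^{\otimes2}\simeq\CL(p)$. Applying $\Phi$ to $\CN\to\CO_p\to\CN(-p)[1]$ gives a triangle
\[
\CG\xrightarrow{\ g\ }\CX\xrightarrow{\BD g}\BD\CG .
\]

The map $g$ induces an isotropic map $g_0:\CG_0\to\CX$, where $\CG_0$ is the part of $\CG$ with phases in $(0,1)$. Suppose that $g_0=0$. Then $H^0(\CG)\to\CX$ vanishes, so $\CX$ injects into $H^0(\BD\CG)$. The composite to the torsion-free quotient $\BD\CG_0$ is $\BD g_0=0$. Thus $\CX$ is contained in a torsion object, which is absurd.

(b) Let $\CG_0\to\CX$ be the given map. The induced map $\CG_0\to\CE$ has torsion-free kernel and torsion cokernel, so its dual $\BD\CE\to\BD\CG_0$ is injective. Hence $\BD f\circ f$ vanishes on the image of $\CG_0$. It factors through a torsion object and is therefore zero. In particular $\CE\neq\CX$, so $\CE$ has rank $1$. Since $\CX/\CE$ is torsion-free, $\BD f$ is surjective. The resulting surjection $\CX/\CE\to\BD\CE$ is between objects of the same class, so it is an isomorphism.
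\end{proof}

Among all sequences \eqref{selfdual}, choose one for which the phase of $\CE$ is largest. This is possible because $\CE$ has rank $1$ and phase $<\frac12$, and the central charge is discrete. Let $v$ be the class of $\CE$, and put $d=d(v)$. By (M2), $M=M_{\sigma_+}(v)$ is a moduli space.

\begin{lem}\label{half}
There is an irreducible closed subvariety $Z\subset M\times F$ of dimension $d+2$ on which $2c(\CE)=c(\CX)$.
\end{lem}

\begin{proof}
Let $\xi\in\Ext^1(\BD\CE,\CE)$ be the class of the chosen sequence. Form the complexes \eqref{complexes} for the filtration $\CE\subset\CX$. Then $K^{++}=\RHom(\BD\CE,\CE)$, and
\[
\chi(K^{++})=-(\lambda-v,v)=2d-3.
\]
The isomorphism of \eqref{selfdual} with its dual gives an anti-automorphism $a\mapsto a^t$ of $K$ compatible with \eqref{complexes}. Put $s(a)=-a^t$.

On $H^1(K)$, the map $s$ is the differential of $\BD:F\to F$, so it is the identity. On $H^0(K)$ it is $-1$. It is also $-1$ on $H^2(K)$, because $(ab)^t=-b^ta^t=ab$ for $a,b\in H^1(K)$. Thus $s$ preserves the Serre pairing and has supertrace $-6$ on $K$.

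The element $\frac12(\mathrm{id}_\CE,-\mathrm{id}_{\BD\CE})\in H^0(K^0)$ is fixed by $s$, and its image in $H^1(K^{++})$ is $\pm\xi$. So $s(\xi)=\xi$. Consequently $s$ acts on the cohomology of $K^{++}$ as $\epsilon$ times the exchange of factors in \eqref{swap}, for a sign $\epsilon$. The supertrace of $s$ on $K^0$ is zero, since $s$ exchanges its two summands. The supertraces on $K^{++}$ and $K^-$ agree by Serre duality, so both equal $-3$. The $\epsilon$-eigencomplex $V$ of the exchange on $\RHom(\BD\CE,\CE)$ therefore satisfies
\[
\chi(V)=\tfrac12\big((2d-3)-3\big)=d-3,\qquad\xi\in H^1(V).
\]

Now let $\CE$ vary in $M$. The complex $V$ has cohomology only in degrees $1$ and $2$, so \'etale locally it is a two-term complex of vector bundles. Every component of the space of pairs $(\CE,[\xi])$ with $[\xi]\in\BP H^1(V)$ thus has dimension at least
\[
2d-\chi(V)-1=d+2.
\]
The open subset where the middle term $\CX$ is stable is nonempty. It maps to $M\times F$, and $c(\CX)=2c(\CE)$ on the image. It suffices to prove that this map has finite fibers.

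Each such extension is isomorphic to its dual, so its inclusion $f:\CE\to\CX$ is isotropic. Moreover $[f]$ determines $[\xi]$. An infinite fiber would therefore give a complete curve $C$ mapping nontrivially to the closed locus of isotropic maps in $\BP\Hom(\CE,\CX)$. By Lemma \ref{metabolic} (b) and the maximality of the phase, every point of this locus gives an exact sequence \eqref{selfdual}. We get a triangle
\[
\CE\boxtimes\CO_C(-1)\to\CX\boxtimes\CO_C\to\BD\CE\boxtimes\CO_C(1).
\]
Pushing forward along $C$ and taking Mukai vectors gives $\deg\CO_C(1)\cdot(\lambda-2v)=0$. This is impossible, since $\lambda$ is primitive.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{verify}]
By (M3), the fibers of $Z\to M$ have dimension at most $2$, and those of $Z\to F$ have dimension at most $d$. At a general point of $Z$, let $T_1$ and $T_2$ be the kernels of the two differentials. They meet trivially. So a general $2$-dimensional subspace of the tangent space containing $T_1$ is transverse to $T_2$.

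It follows that for a general complete intersection $Y\subset M$ of codimension $d$, the image of $Z\cap(Y\times F)$ in $F$ contains a surface. By \eqref{everysurface}, the variety $Y$ meets $c^{-1}(0)$. The set $c^{-1}(0)\subset M$ is a countable union of closed subvarieties, and a very general $Y$ avoids those of dimension less than $d$. So one of them has dimension at least $d$. Thus $v\in N_0$, and Lemma \ref{even} gives $N_0=N$.
\end{proof}

\section{The Beauville--Voisin filtration}\label{secBV}

By Theorem \ref{verify}, the conclusion of Theorem \ref{criterion} holds with no condition on the charges. We deduce the results of the introduction.

\subsection{Proof of Theorem \ref{main}}
Apply Theorem \ref{criterion} with $\CW$ any null family, $\CZ=Z$, and $U=c(Z)$. This gives $0\in c(Z)$.

For optimality, note that no family of positive excess has constant value $0$. Otherwise, comparing it with the families of excess $\geq-1$ in (A2) would give $c(B)=\{0\}$, contrary to (M3). So the locus $\sum c(\CE_i)=0$ is a countable union of subvarieties of dimension at most $\sum d_i$. A very general complete intersection of smaller dimension avoids it. \qed

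\begin{rmk}\label{intrinsic}
By Theorem \ref{main}, the locus $c^{-1}(0)$ meets every half-dimensional subvariety of a moduli space $M$. So it contains a half-dimensional subvariety. Let $c'$ be the map obtained from another presentation of $\CA$. Theorem \ref{main} for $c'$ gives a point of $M$ at which both maps vanish. Since $c-c'$ depends only on the Mukai vector, and the Mukai vectors of moduli spaces generate $N$, we have $c=c'$.
\end{rmk}

\subsection{Proof of Theorem \ref{filtration}}
Let $D$ be an irreducible uniruled divisor in any $4$-dimensional moduli space. It has excess $1$, and each of its points lies on a rational curve, which has excess $-1$. Comparing these families with those of (A2) gives $c(D)\subset c(B)$ and $c(B)\subset c(D)$. Hence the two definitions of $S_i$ agree and are independent of all choices.

\medskip
(a) Let $\CE_1,\dots,\CE_s$ be the Harder--Narasimhan factors of $\CE$. By \eqref{mukai}, the family consisting of the single tuple $(\CE_1,\dots,\CE_s)$ has excess at least $-d(\CE)$. Theorem \ref{criterion} with $\CZ=D^{d(\CE)}$ gives $c(\CE)\in S_{d(\CE)}$.

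For a cubic $4$-fold, take $D$ in the Fano variety of lines. By \cite[Lemma 2.2]{SY}, the class $c_3(\CE)$ is congruent to $2c(\CE)$ modulo $\BQ H^3$. Therefore
\[
c_3(\CE)=-2\big([l_1]+\dots+[l_{d(\CE)}]\big)+m[l_0],
\]
where $l_k\in D$ for $k>0$ and $l_0$ is a canonical line. Taking degrees shows that $m\in\BZ$. The equality holds integrally, since $\CH_1(X)$ is torsion-free \cite[Lemma 1.2]{SY}. The sets $S_i(X)$ are stable under multiplication by integers \cite[Proposition 1.6]{SY}, so \eqref{SYconj} follows.

\medskip
(b) An element of $S_i$ is the constant value of a product of $i$ rational curves in $D$, which has excess $-i$. A subvariety of $M$ of dimension $d+i$ has excess $i$. So (1) implies (2) by Theorem \ref{criterion}.

If (3) fails, a very general complete intersection of codimension $d-i$ avoids $c^{-1}(\alpha)$. So (2) implies (3).

Finally, a subvariety as in (3) has excess $-i$. Comparing it with $D^i$ gives (1).

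\medskip
(c) Put $j=d-i$. By (b), every fiber of $c:M\to G$ over $S_j$ contains a subvariety of dimension $i$. So the locus
\[
\{(\CE,b)\in M\times B^j:c(\CE)=c(b)\}
\]
has an irreducible component which surjects onto $B^j$ with fibers of dimension at least $i$. Let $Z\subset M$ be its image. Then $c(Z)=S_j$, and $Z$ is swept out by constant cycle subvarieties of dimension at least $i$.

A general complete intersection $Y\subset Z$ of codimension $i$ meets all of these subvarieties, so $c(Y)=S_j$. By (b), we have $c(M)=S_d=c(Y)+c(B^i)$. Hence (M3) gives $\dim Y\geq2j$, that is, $\dim Z\geq2d-i$.

By \cite[Theorem 1.3]{V2}, a subvariety whose points have orbits of dimension at least $i$ has dimension at most $2d-i$. When equality holds, it is algebraically coisotropic and its general fibers are $i$-dimensional constant cycle subvarieties. This applies to $Z$. \qed

\end{document}
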